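\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}

\title[One-cusped hyperbolic manifolds]{One-cusped hyperbolic manifolds\\ with prescribed cusp section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farrell and Zdravkovska asked whether every closed flat manifold is the cusp section of a hyperbolic manifold with a single cusp. Allowing non-orientable hyperbolic manifolds, we prove this in every dimension for all flat manifolds whose holonomy group has no element of order $8$, or is a $2$-group, or is abelian.

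More generally, we show that one bordism class is the only obstruction to realising a given collection of cusps by a finite-volume manifold with holonomy in $O(q,\Q)$. On the way, we show that every torsion-free convex cocompact subgroup of $O(q,\Q)$, for $q$ isotropic, lies in a cocompact lattice.
\end{abstract}

\maketitle

\section{Introduction}

A complete hyperbolic $n$-manifold of finite volume is the union of a compact piece and finitely many cusps. Each cusp is diffeomorphic to $N\times[0,\infty)$, where the \emph{cusp section} $N$ is a closed flat $(n-1)$-manifold. Such an $N$ is the quotient of a torus by a free action of its holonomy group, which is finite. Our manifolds are not assumed to be orientable.

Hamrick and Royster \cite{HR} proved that every closed flat manifold is a boundary. Farrell and Zdravkovska \cite{FZ} asked whether it is always the cusp section of a hyperbolic manifold with only one cusp. Long and Reid \cite{LR} showed that the $\eta$-invariant can prevent this if the hyperbolic manifold is required to be orientable. Without that requirement, we give a positive answer under a hypothesis on the holonomy.

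\begin{thm}\label{thm:main}
Let $N$ be a closed flat manifold of dimension $d\geq1$ with holonomy group $F$. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $F$ has no element of order $8$;
\item[(ii)] $F$ is a $2$-group, or is abelian;
\item[(iii)] $F$ is conjugate in $\mathrm{GL}(d,\Q)$ to a group of signed permutation matrices.
\end{enumerate}
Then $N$ is diffeomorphic to the cusp section of a finite-volume hyperbolic $(d+1)$-manifold with exactly one cusp.
\end{thm}

This covers all flat manifolds of dimension at most $4$, all those with holonomy of odd or prime-power order, and all those tiled by cubes. It does not settle the question for every $N$: see Section~\ref{sec:remaining}.

Every flat manifold is known to occur as one cusp section among possibly many \cite{Ni,LR2,McR}. In dimension $4$, one-cusped manifolds were built by Kolpakov and Martelli \cite{KM} for the $3$-torus and by Kolpakov and Slavich \cite{KS} for the half-twist manifold. Ferrari, Kolpakov and Slavich \cite{FKS} found a manifold with $24$ cusps, all of Hantzsche--Wendt type, and Chen and Rizzi \cite{CR} realised every flat $3$-manifold by a cusp-transitive manifold. As far as we know, no one-cusped hyperbolic manifold of dimension $n\geq5$ appears in the literature, whatever its cusp section. Stover \cite{St} proved that arithmetic ones do not exist for $n\geq30$.

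Let $q$ be an isotropic rational quadratic form of signature $(n,1)$, $n\geq3$, and let $G<O(q,\Q)$ be the subgroup preserving $\HH^n$. We call a hyperbolic manifold \emph{rational} if its transition maps lie in $G$. The section of a rational cusp, together with its holonomy and stable tangent bundle, defines a class in a bordism group $\Theta$ described in Section~\ref{sec:rational}.

\begin{thm}\label{thm:criterion}
A finite collection of rational cusps is the full set of cusps of a complete finite-volume rational hyperbolic manifold, possibly disconnected, if and only if the sum of their classes vanishes in $\Theta$.
\end{thm}

The proof writes the desired manifold as a sum of compact pieces with signs. The next theorem lets us replace a negative piece by its complement in a closed manifold, without creating new cusps.

\begin{thm}\label{thm:closed}
Every compact convex rational hyperbolic manifold embeds isometrically in a closed rational hyperbolic $n$-manifold. Thus every torsion-free convex cocompact subgroup of $G$ lies in a cocompact lattice contained in $G$.
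\end{thm}

Several of our tools adapt known ideas. The amalgams of Section~\ref{sec:amalgams} are related to the combination theorem of Baker and Cooper \cite{BC} and to the connected intersection theorems of \cite{HW,Sh}, and we use them in the spirit of strict hyperbolisation \cite{CD}. The gluing in Section~\ref{sec:closed} follows the scheme of Agol \cite{Agol}. Section~\ref{sec:obstruction} uses the involutions of \cite{HR} and the stable idempotent of a fusion system \cite{Ra}.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} fixes notation and recalls the separability results we need. In Section~\ref{sec:walls} we construct large convex manifolds with small boundary, and from them convex cocompact substitutes for hyperplanes. These are amalgamated in Section~\ref{sec:amalgams}. Theorem~\ref{thm:closed} is proved in Section~\ref{sec:closed} and Theorem~\ref{thm:criterion} in Section~\ref{sec:capping}. In Section~\ref{sec:obstruction} we show that the obstruction vanishes and deduce Theorem~\ref{thm:main}.

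\section{Preliminaries}\label{sec:prelim}

\subsection{Rational manifolds and their bordism}\label{sec:rational}
We keep $q$ and $G$ as above and put $d=n-1$. The group $G$ is dense in $\mathrm{Isom}(\HH^n)$. A \emph{convex manifold} is a finite disjoint union of quotients of closed convex subsets of $\HH^n$ by discrete torsion-free subgroups of $G$. We write $\Nb_R$ for the closed $R$-neighbourhood.

Give $G$ the discrete topology. The homotopy equivalence $\mathrm{Isom}(\HH^n)\simeq O(n)$ associates a vector bundle $\mathcal T$ of rank $n$ with each flat $G$-bundle. Let $\Theta$ be the bordism group of closed $d$-manifolds $Y$ equipped with a flat $G$-bundle and a stable isomorphism $TY\oplus\R\cong\mathcal T$. In terms of Thom spectra,
\[
\Theta=\pi_{-1}\bigl(BG^{-\mathcal T}\bigr).
\]
A closed co-oriented hypersurface in a rational manifold has a class in $\Theta$.

A \emph{M\"obius manifold} is a $d$-manifold with charts in $S^d=\partial\HH^n$ and transition maps in $G$. A sufficiently large conformal metric on a compact M\"obius manifold $Z$ determines, by taking envelopes of horospheres, a rational hyperbolic structure on $Z\times[0,\infty)$. Its vertical rays are geodesic, its second coordinate is a convex function, and its boundary at infinity is $Z$. We call it the \emph{end} of $Z$. The construction is local, and small round balls in $Z$ bound half-spaces in the end. A closed $Z$ is \emph{Kleinian} if each of its components is a component of the conformal boundary of $\HH^n/\Delta$, for some torsion-free convex cocompact $\Delta<G$.

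\subsection{Separability}
By \cite{BHW}, there is a finite-index subgroup $\Gamma<O(q,\Z)\cap G$ in which every geometrically finite subgroup is a retract of a finite-index subgroup, and hence is separable. We take $\Gamma$ neat, so that $M_0=\HH^n/\Gamma$ is a manifold with toral cusps. We shall use two facts.

\begin{enumerate}
\item[(S1)] If $\Delta<\Lambda<\Gamma$ and $\Delta$ is geometrically finite, then any compact subset of $\HH^n/\Delta$ embeds in $\HH^n/\Lambda'$ for some finite-index subgroup $\Lambda'<\Lambda$ that contains $\Delta$ and retracts onto it.
\item[(S2)] Let $P,P_1,\dots,P_m<\Delta<\Gamma$, all but $\Gamma$ being convex cocompact, and let $P$ meet every conjugate of each $P_j$ in $\Delta$ trivially. Then there are a finite-index normal subgroup $\Delta'<\Delta$ and a homomorphism $\Delta'\to P$ that is the identity on $P\cap\Delta'$ and kills the intersection of $\Delta'$ with every conjugate of each $P_j$.
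\end{enumerate}

In (S2), rational hyperplanes cubulate $\Delta$ by \cite{BW}, so $\Delta$ is virtually special by \cite{Agol}. The case $m=1$ is then \cite[Theorem~1.6]{Sh}. The general case has the same proof, because the trivial wall projections given by \cite[Theorem~1.7]{Sh} for the pairs $(P,P_j)$ persist in a common finite cover.

\subsection{Straight spaces}
Let $\wt X$ be a connected proper length space with a map $\mathrm{dev}\colon\wt X\to\HH^n$ that preserves lengths of paths. We call it \emph{$(c,\kappa)$-straight} if any two points $x,y$ at distance at most $\kappa$ satisfy
\[
\mathrm{dist}(x,y)\leq\mathrm{dist}(\mathrm{dev}\,x,\mathrm{dev}\,y)+c,
\]
and coincide when their images do. Geodesics then develop to local quasi-geodesics. The local-to-global principle \cite[Chapter~3]{CDP} gives the following.

\begin{lemma}\label{lem:straight}
If $\wt X$ is $(c,\kappa)$-straight and $\kappa$ is large in terms of $c$, then $\mathrm{dev}$ is an injective quasi-isometric embedding with quasiconvex image. The constants depend only on $c$.
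\end{lemma}

We then simply call $\wt X$ \emph{straight}. A closed convex set is \emph{fat} if it is bounded, or lies between $\Nb_1(C)$ and $\Nb_R(C)$ for some convex set $C$ and some $R$. A sufficiently long segment that stays within a given distance of a fat set has its midpoint in that set.

\begin{lemma}\label{lem:union}
Let $D_1,\dots,D_m\subset\HH^n$ be closed convex sets, all but at most one of them fat, and let $U$ be any closed convex set. Two points $x,y$ joined by a path in $U\cap\bigcup D_i$ are joined there by a path of length at most $\mathrm{dist}(x,y)+c$. Here $c$ depends only on $m$ and the fatness constants.
\end{lemma}

\begin{proof}
A shortest path consists of at most $m$ segments, lying in different sets $D_i$. Approximate its vertices by a tree. If the path is much longer than $\mathrm{dist}(x,y)$, two of its segments stay a bounded distance apart along a long interval. One of them lies in a fat set, which therefore contains the middle point of the other along this interval. This gives a shortcut.
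\end{proof}

\section{Constructing walls}\label{sec:walls}

\subsection{Sparse hypersurfaces}
For each cusp of $M_0$ choose $d$ rational hyperplanes through a corresponding parabolic point, whose traces on a horosphere have independent normals. Scale $q$ so that its bilinear form is integral. If $v$ is an integral normal vector to a translate of one of the hyperplanes, and $\gamma\equiv1\pmod m$, then
\begin{equation}\label{eq:congruence}
v\cdot\gamma v=v\cdot v\qquad\text{or}\qquad|v\cdot\gamma v|\geq m-v\cdot v.
\end{equation}
For large $m$, the second alternative says that the two hyperplanes are far apart. In the first, $v-\gamma v$ is isotropic and divisible by $m$. The hyperplanes are then coherently co-oriented, and they are either equal or parallel at a cusp, at Euclidean distance at least a constant times $m$.

We replace $\Gamma$ by such a congruence subgroup. Now $M_0$ contains embedded co-oriented totally geodesic hypersurfaces $\Sigma_1,\dots,\Sigma_s$. Each meets any cusp in parallel, coherently co-oriented sheets, and every cusp is met in $d$ independent directions. The group $\Gamma$ and the number $s$ are fixed from now on. We also fix cusp neighbourhoods $\{h\geq1\}$ in which all $\Sigma_i$ are vertical, $h$ being the height in the upper half-space model.

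\begin{lemma}\label{lem:avoid}
Let $Y$ be a compact convex manifold with $\pi_1Y<\Gamma$, and let $\kappa>0$. There are a finite cover $M$ of $M_0$ containing a finite cover $Y'$ of $Y$, and unions $\Sigma_i'$ of components of the preimage of $\Sigma_i$, such that:
\begin{enumerate}
\item[(a)] $\Sigma_i'$ misses $Y'$ and meets every cusp met by the preimage of $\Sigma_i$;
\item[(b)] a $\kappa$-ball in $\HH^n$ that meets two lifts of one component of $\Sigma_i'$ lies in a horoball $\{h\geq1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a deep congruence cover, and to the corresponding cover $Y'$ of $Y$. Then (b) holds by \eqref{eq:congruence}. Let $\Sigma$ be a component of the preimage of some $\Sigma_i$. As $\wt Y$ is convex and has bounded height, the lifts of $\Sigma$ that meet $\wt Y$ are pairwise as far apart as we wish. Let $H_1,\dots,H_l$ represent their $\pi_1Y'$-orbits.

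By (S1), choose a finite cover $\widehat\Sigma_j$ of $\Sigma$ in which a large neighbourhood of $(H_j\cap\wt Y)/\mathrm{Stab}_{\pi_1Y'}(H_j)$ embeds, and attach it to $Y'$ along this quotient. A short path in the universal cover of the union meets at most one hyperplane and one copy of $\wt Y$. By Lemmas~\ref{lem:straight} and~\ref{lem:union}, the union embeds in $\HH^n/\Delta$ with $\Delta<\Gamma$ geometrically finite, and no two hyperplanes of its universal cover are asymptotic.

In each cusp of each $\widehat\Sigma_j$, draw an arc at height $1$ to the next parallel lift of $\Sigma$. Its endpoint lies in none of the $\widehat\Sigma_j$. By (S1), the union of these arcs, of $Y'$, and of the $\widehat\Sigma_j$ truncated at height $1$ embeds in a finite cover. There the only components over $\Sigma$ that meet $Y'$ are the $\widehat\Sigma_j$. The arcs show that every cusp met by one of them is also met by a component missing $Y'$. Do this for each $\Sigma$ and intersect the resulting subgroups.
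\end{proof}

\subsection{Large chambers}
Let $k$ be a large prime. Intersection numbers with the $\Sigma_i'$ define a possibly disconnected cover of $M$ with group $(\Z/k)^s$. The preimage of a component of $\Sigma_i'$ splits into $k$ \emph{levels}, according to the $i$-th coordinate. We select one level for each component, so that the levels selected for different components of $\Sigma_i'$ are far apart. Then (b) holds for any two selected hyperplanes of $\HH^n$ with the same index $i$.

The selected hyperplanes cut $\HH^n$ into convex \emph{chambers}. In any horoball, the lifts of a component that enters it run through all levels with period $O(k)$, by coherence of the co-orientations. So the horosphere $\{h=1\}$ is cut into cells of diameter at most $Ck$, with $C$ independent of $k$. Truncate each ideal vertex of each chamber equivariantly, by a hemisphere of radius $2Ck$ centred below its cell. The truncated chambers of the cover form, as a disjoint union, a compact convex manifold $K_k$. It contains $k^s$ copies of $Y'$, and
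\begin{equation}\label{eq:area}
\mathrm{area}\,\partial\Nb_1(K_k)=O(k^{s-1}\log k).
\end{equation}
Indeed, $O(k^{s-1})$ unit balls cover $\partial K_k$ outside the cusps. The same number suffices in each of the $O(\log k)$ dyadic ranges of height, and for the truncation faces, which have bounded diameter. By convexity each ball contributes bounded area.

A \emph{chain} is a family of selected hyperplanes bounding one chamber, which is connected under the relation of meeting in $\HH^n\cup S^d$.

\begin{lemma}\label{lem:chain}
There are $R,C'>0$ such that, if $\kappa$ is large, every chain at distance at least $t\geq R$ from a point $x$ has visual diameter at most $C'e^{-t}$ from $x$. The constants and the lower bound on $\kappa$ depend only on $s$.
\end{lemma}

\begin{proof}
By (b), a $\kappa$-ball meets at most $2s$ hyperplanes bounding a given chamber, since at most two parallel ones bound it. We show by induction on the number of members that a finite chain whose largest member $H$ has small visual diameter $\delta$ has visual diameter at most $10s\delta$. The members of diameter at least $\delta/10s$ within visual distance $5s\delta$ of $H$ all meet a ball of radius depending only on $s$. Hence there are at most $2s$ of them. A subchain of smaller members has diameter at most $\delta$ by induction. Starting from $H$, the chain therefore cannot travel further than $4s\delta$.
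\end{proof}

Increase $R$ so that $C'e^{-R}$ is small. Let $\wt K$ be a truncated chamber and $\wt Z$ a component of its boundary. The selected hyperplanes supporting $\wt Z$ form a chain. By Lemma~\ref{lem:chain}, the convex hull of the limit set of $\wt Z$ lies in $\wt K$ and within distance $R$ of this chain. By local finiteness, the stabiliser of $\wt Z$ acts cocompactly on that region. So \emph{the stabiliser of $\wt Z$ is convex cocompact, and its hull lies within distance $R$ of the selected hyperplanes.}

\begin{prop}\label{prop:host}
Let $Y$ be a compact convex manifold with $\pi_1Y<\Gamma$. For large primes $k$ there are compact convex manifolds $K_k$ immersed in $M_0$, satisfying \eqref{eq:area} and containing $k^s$ disjoint finite covers of $Y$. Moreover, the pullback to these covers of any flat principal bundle on $Y$ extends to a flat bundle on $K_k$ that is trivial near $\partial K_k$.
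\end{prop}

\begin{proof}
First apply the construction to $\Nb_{R+1}(Y)$. We get a compact convex manifold containing a cover $Y'$ of $Y$, in which $Y'$ misses the hulls of the boundary groups. Hence $\pi_1Y'$ meets their conjugates trivially. By (S2) there is a finite cover $Y^+$ of this manifold, containing a cover $Y''$ of $Y'$, such that $\pi_1Y''\to\pi_1Y$ extends to $\pi_1Y^+$ and kills all boundary groups. Bundles thus extend from $Y''$ to $Y^+$, trivially on the boundary. Now apply the construction to $\Nb_1(Y^+)$ and extend trivially.
\end{proof}

\subsection{Walls}

\begin{defn}
A \emph{wall} is a convex cocompact subgroup of a $G$-conjugate of $\Gamma$, together with an invariant partition of its domain of discontinuity into non-empty open sets $\Omega^+$ and $\Omega^-$. Its \emph{sides} are $H^\pm=\Nb_1(\mathrm{hull}(S^d\setminus\Omega^\mp))$, and its \emph{slab} is $D=H^+\cap H^-$.
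\end{defn}

Every point lies on a geodesic with an end in the limit set, so the interiors of the sides cover $\HH^n$. In particular $\partial H^\pm\subset D$. From a point far from the hull of the limit set, one of $\Omega^\pm$ looks small. Hence $D$ is fat and the group acts cocompactly on it.

\begin{prop}\label{prop:wall}
For every round sphere in $S^d$ and every $\varepsilon>0$, there is a wall for which the two components of the complement of the $\varepsilon$-neighbourhood of the sphere lie in $\Omega^+$ and $\Omega^-$ respectively.
\end{prop}

\begin{proof}
Given $t$, take $\kappa$ and then $k$ large. There is a point $x$ outside the horoballs that lies on a selected hyperplane $H$ and at distance at least $t$ from all others. Indeed, (b) deals with those of the same index, and the other coordinates of $x$ in $(\Z/k)^s$ can be chosen far from all selected levels. Let $\wt Z$ be the boundary component through $x$ of an adjacent truncated chamber. Deleting $H$ from its chain leaves chains that touch $H$ and are visually small by Lemma~\ref{lem:chain}. So $\wt Z$ looks arbitrarily close to $H$ from $x$. Its two sides give the partition. We obtain all other spheres by density of $G$.
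\end{proof}

\section{Amalgamating walls}\label{sec:amalgams}

\subsection{Atlases}
Let $X$ be a compact metric polyhedron with a flat $S^d$-bundle with group $G$, and a continuous section. Fix $\delta>0$ so that sets of diameter at most $2n\delta$ lie in flat charts. An \emph{atlas} on $X$ is a finite cover by open sets $O_a$ of diameter less than $\delta$, with a wall $(\Gamma_a,\Omega_a^\pm)$ in a chart around each $O_a$. We require that the section maps $\overline O_a$ into $\Omega_a^+$, and that $H_a^+$ lies in a given small half-space, called the half-space of the wall.

Two indices are \emph{near} if their open sets are within distance $\delta$. A set of indices is \emph{connected} if it is so for this relation. A connected set $\sigma$ with at most $n$ elements lies in one chart, where we put $\Gamma_\sigma=\bigcap_{a\in\sigma}\Gamma_a$. This group is convex cocompact, as the $\Gamma_a$ lie in commensurable lattices. We also require that
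\[
\Gamma_\sigma=1\quad\text{when }|\sigma|=n.
\]
Arbitrarily fine atlases exist: $n$ generic round spheres in $S^{n-1}$ have no common point, and Proposition~\ref{prop:wall} applies. We put $\Gamma_\sigma=1$ for larger connected sets, and for a formal index set $\infty$ containing all others. We may always replace the $\Gamma_a$ by finite-index subgroups.

Suppose that a compact M\"obius manifold $Z$ maps to $X$, so that the bundle and section pull back to those of $Z$. If the atlas is fine enough, the walls whose sets $O_a$ meet the image pull back to a finite \emph{family} of walls in the end of $Z$. Their sets $\Omega^+$ cover $Z$. Two of them are \emph{neighbours} if their half-spaces meet. Neighbours have distinct near indices and are positioned as in the chart.

\subsection{Exact systems}
A \emph{system} is a choice of finite-index subgroups $\Gamma'_\sigma<\Gamma_\sigma$ with $\Gamma'_\tau=\Gamma_\tau\cap\Gamma'_\sigma$ whenever $\sigma\subset\tau$. Fix a base point $o\in\HH^n$ in the chart of each $\sigma$. The system is \emph{$r$-exact} if, for all $\sigma\subset\tau,\upsilon$ and $\gamma\in\Gamma'_\sigma$,
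\[
\mathrm{dist}(\Gamma_\tau o,\gamma\Gamma_\upsilon o)\leq r\quad\Longrightarrow\quad\gamma\in\Gamma'_\tau\Gamma'_\upsilon.
\]

A \emph{configuration} is a finite family of pieces $D_i$ in a rational hyperbolic manifold, each an embedded copy of a convex set on which some $\Gamma_{\sigma_i}$ acts cocompactly. If $D_i$ meets $D_j$, we require that $\sigma_i\cup\sigma_j$ is connected and that the pieces are positioned as in the charts. We allow one further compact piece, the \emph{base}, with index $\infty$. Let $Y_0$ be the union of the pieces. The \emph{amalgam} $Y$ is the quotient of $Y_0$ by the equivalence relation generated by the actions of $\Gamma'_{\sigma_i}$ on $D_i$.

A \emph{gallery} is a sequence of paths $p_j$ in pieces $D_{i_j}$, such that any two consecutive paths can be concatenated after translating each by an element of the group $\Gamma'_{\sigma_{i_j}}$ of its piece.

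\begin{lemma}\label{lem:lift}
Fix a configuration and $\kappa>0$. If the system is $r$-exact with $r$ large, then the paths of any gallery of total length at most $\kappa$ can be translated so that they all concatenate in $Y_0$.
\end{lemma}

\begin{proof}
Suppose that $p_0,\dots,p_j$ concatenate and end at $x$. Let $\tau$ be the union of their index sets, and put $\upsilon=\sigma_{i_j}\cup\sigma_{i_{j+1}}$. A point close to orbits of several subgroups of commensurable lattices is close to an orbit of their intersection. Hence $x$ is within a bounded distance of $\Gamma_\tau o$. The bound depends only on the configuration and $\kappa$: when $\Gamma_\tau=1$, use the shortest final part of the gallery whose groups intersect trivially.

Also $x\in\gamma(D_{i_j}\cap D_{i_{j+1}})$, where $\gamma\in\Gamma'_{\sigma_{i_j}}$ and a translate of $p_{j+1}$ starts at $\gamma^{-1}x$. So $x$ is within a bounded distance of $\gamma\Gamma_\upsilon o$. Exactness gives $\gamma=\gamma_1\gamma_2$ with $\gamma_1\in\Gamma'_\tau$ and $\gamma_2\in\Gamma'_\upsilon$. Move $p_0,\dots,p_j$ by $\gamma_1^{-1}$, and that translate of $p_{j+1}$ by $\gamma_2$.
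\end{proof}

Galleries of length zero show that each $D_i/\Gamma'_{\sigma_i}$ embeds in $Y$, that two of them meet exactly in the image of $D_i\cap D_j$, and that $Y$ is compact and locally isomorphic to $Y_0$. The lemma then says that \emph{paths of length at most $\kappa$ in $Y$ lift to $Y_0$.}

\begin{lemma}\label{lem:system}
For every $r$ there is an $r$-exact system with the following property. For each index $a$ there are homomorphisms $\rho_a\colon\Gamma'_\sigma\to\Gamma'_a$, compatible with inclusions, which are the inclusion when $a\in\sigma$.
\end{lemma}

\begin{proof}
We use descending induction on $|\sigma|$, for all $r$ at once. Given $\sigma$, consider the configuration in $\HH^n$ formed by the fat sets $D_\tau=\Nb_{r+1}(\mathrm{hull}(\Gamma_\tau o))$, for $\tau\supsetneq\sigma$. Their union is star-shaped. Take the system on larger index sets to be $r'$-exact with $r'$ very large. By Lemmas~\ref{lem:union} and~\ref{lem:lift}, the universal cover of the amalgam $Y$ is straight. So $\pi_1Y$ is a convex cocompact subgroup $\Delta<\Gamma_\sigma$, and $Y$ embeds in $\HH^n/\Delta$.

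By (S1), choose $\Gamma'_\sigma>\Delta$ that retracts onto $\Delta$, with $Y$ embedded in $\HH^n/\Gamma'_\sigma$. The description of the pieces of $Y$ and of their intersections gives $\Gamma'_\sigma\cap\Gamma_\tau=\Gamma'_\tau$ and $r$-exactness at $\sigma$.

We define $\rho_a$ by the same induction. If $a\notin\sigma$, the homomorphisms already defined on the $\Gamma'_\tau$ give a flat bundle on $Y$, hence a homomorphism on $\Delta$. Compose it with the retraction.
\end{proof}

Thus every amalgam carries, for each $a$, a flat principal $\Gamma'_a$-bundle that is trivial on the base. From now on, $r$ is chosen large after finitely many configurations have been fixed.

\subsection{Cutting along walls}
Suppose that some pieces of a configuration are slabs of walls, and declare some of these walls \emph{active}. The \emph{cut space} of $Y$ consists of the points of $Y$ together with a sign for each active slab through the point. Locally it is $Y\cap U$, where $U$ is the intersection of the chosen sides $H^\pm$. In other words, each active slab is kept twice, once with each side. The cut space of $Y_0$ is the disjoint union of its \emph{cells}, obtained by choosing one side of every active wall. The \emph{inner cell} is the one with all signs negative.

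The \emph{back} of the cut space is the set given locally by $\partial U$. All of $\partial U$ is present near such a point, because $\partial H^\pm\subset D$. The outward unit normals of a convex set are identified, through the endpoints of their rays, with an open subset of $S^d$. So the outward unit normals to the back form a closed M\"obius manifold.

\begin{lemma}\label{lem:complete}
Every compact subset of a M\"obius manifold has a neighbourhood that embeds in a closed M\"obius manifold.
\end{lemma}

\begin{proof}
Take a family of active walls covering a larger compact set. Over a neighbourhood of the given set the inner cell is bounded, and we include that part in the base. The normals to its back give the required embedding in the manifold of normals to the back of the cut amalgam.
\end{proof}

Now let $Z$ be closed, let $\A$ be a family of walls on $Z$, and let the active subfamily $\A'$ still cover $Z$. As base take $Z\times[0,T]$, with $T$ so large that it contains the inner cell. Denote the amalgam of the base and the slabs by $Y(Z,\A)$. The inner cell is open and closed in the cut space, and we call the rest the \emph{outer part}. Let $B(Z,\A')$ be the manifold of normals to the back of the outer part. It does not depend on the base or on the inactive walls.

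\begin{prop}\label{prop:outer}
For large $r$, the outer part embeds in a compact convex manifold, and $B(Z,\A')$ is Kleinian.
\end{prop}

\begin{proof}
Let $\wt X$ be the holonomy cover of a component, with group $\Delta$. A path of length at most $\kappa$ lifts to a cell of $Y_0$ other than the inner one. That cell lies in some $H_a^+$, hence in an embedded half-space. There it is the intersection of a convex set with a union of boundedly many fat sets. By Lemma~\ref{lem:union}, $\wt X$ is straight, with $c$ independent of $\kappa$. So it embeds in $\HH^n$ and $\Delta$ is convex cocompact.

An element of finite order fixes a point at bounded distance from $\wt X$, so it is the holonomy of a loop of length at most $\kappa$. Lift the loop to the half-space, with both ends in the same piece. The element is then conjugate into the group of that piece, and so is trivial.

Let $x\in\wt X$ lie on the back. A short path from $x$ lifts to one cell, so it stays in the convex set $U$ at $x$. By quasiconvexity, every geodesic from $x$ to a point of $\wt X$ makes an angle of at least $\pi/2-\epsilon$ with any outward normal at $x$, where $\epsilon\to0$ as $\kappa\to\infty$. Normal rays therefore end outside the limit set. If the rays from $x$ and $x'$ have the same endpoint, the two angle bounds force $x$ and $x'$ to be close. Each then lies in the set $U$ of the other, which gives $x=x'$. So the normals embed in the conformal boundary of $\HH^n/\Delta$, with open and closed image.
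\end{proof}

\section{Closing up a convex manifold}\label{sec:closed}

In this section we prove Theorem~\ref{thm:closed} for a compact convex manifold $W$.

\subsection{Counting walls}
Delete from $M_0$ the points of height greater than $2$, and in each cusp identify $(x,1)$ with $(2x,2)$. This dilation lies in $G$. We obtain a compact polyhedron $\mathfrak B$ with a flat $G$-bundle and local developing maps. Call a compact convex manifold $C$ \emph{admissible} if it comes with a map $\Nb_1(C)\to\mathfrak B\sqcup\Nb_1(W)$ compatible with the developing maps.

Then $W$ is admissible, and so is any $C$ immersed in $M_0$. Indeed, $\Nb_1(C)$ enters the cusps in simply connected sets. We lift each of them to a horoball, and send $(x,h)$ to $2^{-j}(x,h)$ when $2^j\leq h\leq2^{j+1}$.

Let $X$ be the total space of the flat $S^d$-bundle over $\mathfrak B\sqcup\Nb_1(W)$, with the tautological section. The conformal boundary of an admissible $C$ is identified with $\partial\Nb_1(C)$, and so maps to $X$. These maps are uniformly Lipschitz for the local visual metrics, and uniformly short loops in $\Nb_1(C)$ have trivial holonomy. So one atlas on $X$ is fine enough for all admissible $C$, with half-spaces missing $\Nb_1(C)$. The intersection of the negative sides of the resulting walls is a compact convex manifold $Q(C)\supset C$, the \emph{core}.

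Number the indices $1,\dots,m$. The \emph{type} of a wall of $C$ is defined recursively: it is the index of the wall, together with the set of types of its neighbours of smaller index. There are finitely many types. Let $\mu(C)$ be the vector that counts the walls of $C$ according to their type and the set of indices of all their neighbours.

\begin{lemma}
There are simply connected admissible $C_1,\dots,C_l$ such that the $\mu(C_i)$ form a basis of the rational span of all $\mu(C)$.
\end{lemma}

\begin{proof}
The contribution of a wall to $\mu$ depends only on the convex set within a bounded distance $R_0$ of the point where the wall's chart is taken. For connected $C$, cover $\wt C$ by the translates $\gamma B$, $\gamma\in\pi_1C$, of a ball so large that the cover has Lebesgue number greater than $2R_0+2$. Then
\[
\mu(C)=\sum_I(-1)^{|I|+1}\mu\Bigl(\wt C\cap\bigcap_{\gamma\in I}\gamma B\Bigr),
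\]
where $I$ runs over the non-empty finite subsets of $\pi_1C$ up to translation. To see this for a given wall, choose $\gamma B$ containing its $R_0$-ball. The terms $I$ and $I\cup\{\gamma\}$ cancel for $\gamma\notin I$, leaving only $\{\gamma\}$.
\end{proof}

Shrink the groups $\Gamma_a$ so that all walls of the $C_i\subset\HH^n$ have their groups in $\Gamma$. Take an $r$-exact system with $r$ large. By Lemmas~\ref{lem:union} and~\ref{lem:lift}, the amalgam $Y_i$ of $Q(C_i)$ and its slabs is straight. It therefore embeds in a compact convex manifold with group in $\Gamma$.

Apply Proposition~\ref{prop:host} to each of these manifolds, and let $K_k$ be the disjoint union of the results. By \eqref{eq:area}, $K_k$ has $o(k^s)$ walls. For a fixed integer $e>0$ we can thus write
\begin{equation}\label{eq:balance}
e\mu(W)+e\mu(K_k)=\sum c_i\,\mu(C_i),\qquad c_i\in\Z,\quad c_i=o(k^s).
\end{equation}
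Take $e$ copies of $Q(W)\sqcup Q(K_k)$, and cut them along the slabs of the embedded covers of the $Y_i$. Among the components there are at least $k^s$ copies of each $Q(C_i)$. For large $k$ we can delete $c_i$ of them if $c_i>0$, and add $-c_i$ new ones otherwise. Call the result $X_m$. The slabs of the cores are given the sign $-$.

\subsection{Gluing}
For a type $\tau$ of index $a$, let $D_\tau$ be $D_a/\Gamma'_a$ cut along the walls of smaller index listed in $\tau$. We construct compact spaces $X_j$, for $j=m,\dots,0$. Each has closed subsets $X_{\tau,\pm}$, called slabs, for the types of index at most $j$, and locally isometric maps $X_{\tau,\pm}\to D_\tau$. They will satisfy the following conditions.

\begin{enumerate}
\item[(a)] The slabs through a point have distinct indices, and near the point $X_j$ is the intersection of the corresponding sides $H^\pm$. On $X_{\tau,\pm}$, the slabs of smaller index, with their types, signs and maps, are pulled back from $D_\tau$.
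\item[(b)] Each point of $D_\tau$ has equally many preimages in $X_{\tau,+}$ and $X_{\tau,-}$, if we count only preimages lying in no negative slab of larger index.
\item[(c)] For each $a$ there is a flat principal $\Gamma'_a$-bundle on $X_j$. Over each slab it is identified with the bundle given by $\rho_a$, compatibly on overlaps. All these bundles are trivial over a copy of $W$ disjoint from the slabs.
\end{enumerate}

For $X_m$, condition (a) follows from Lemma~\ref{lem:lift}, applied to the $Y_i$ and to the finitely many local configurations occurring in cores. Condition (c) follows from Proposition~\ref{prop:host}. The slabs created by cutting contribute equally to both sides of (b). The contribution of a core is a linear function of its vector $\mu$, so (b) follows from \eqref{eq:balance}.

Given $X_j$, let $\tau$ have index $j$. By (a), the maps $X_{\tau,\pm}\to D_\tau$ are finite coverings of some of the components. By (b), their degrees agree over each component. The components of $D_\tau$ are compact convex manifolds with groups $\Lambda<\Gamma'_j$. By separability, there is a finite-index normal subgroup $\Gamma''<\Gamma'_j$ such that each $\Gamma''\cap\Lambda$ lies in the groups of all these coverings, for all $\tau$ of index $j$.

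Pass to the $\Gamma'_j/\Gamma''$-cover of $X_j$ given by (c). Over each component of $D_\tau$, all components of the new $X_{\tau,\pm}$ are copies of the cover with group $\Gamma''\cap\Lambda$. There are equally many of each sign. Identify them in pairs over $D_\tau$, and call the result $X_{j-1}$.

Locally we have glued $H^+\cap U$ to $H^-\cap U$ along $D\cap U$, which gives $U$. The slabs of smaller index match by (a), and the bundles match by (c). The counts in (b) are all multiplied by the degree of the cover, and $W$ lifts. So the three conditions persist.

The space $X_0$ has no slabs. It is a closed rational hyperbolic manifold containing $W$, and Theorem~\ref{thm:closed} is proved. \qed

\section{Capping off the cusps}\label{sec:capping}

\subsection{Blocks}
A \emph{block} is a compact $n$-dimensional submanifold, with $C^1$ boundary, of a compact convex manifold. Let $\mathcal H$ be the abelian group generated by the germs of rational hyperbolic manifolds along closed connected co-oriented hypersurfaces, with two kinds of relations: reversing the co-orientation changes the sign, and the boundary of a block is zero.

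\begin{lemma}\label{lem:cap}
If a rational hyperbolic manifold has compact boundary that vanishes in $\mathcal H$, then a compact rational manifold can be attached so as to leave no boundary.
\end{lemma}

\begin{proof}
The boundary is cancelled by a signed sum of boundaries of blocks. By Theorem~\ref{thm:closed}, each negative block can be replaced by its complement in a closed manifold. All boundary components now match in opposite pairs, and we glue them.
\end{proof}

For Kleinian $Z$, let $\langle Z\rangle\in\mathcal H$ be the class of a section of its end, co-oriented towards infinity. It does not depend on the section.

Given an amalgam with base $Z\times[0,T]$, we thicken it slightly to a smooth compact manifold. We call its boundary, apart from $Z\times\{0\}$, the \emph{front}. The cut space thickens likewise, if we also push its back slightly outwards along the normals. An embedding of the cut space extends to a small enough thickening. By Proposition~\ref{prop:outer}, the thickened outer part is a block, so
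\begin{equation}\label{eq:front}
[\text{front of }Y(Z,\A)]=-\langle B(Z,\A')\rangle\quad\text{in }\mathcal H.
\end{equation}

\subsection{Cutting and pasting}
A \emph{quadruple} consists of four closed M\"obius manifolds
\[
Z_{ij}=A_i\cup(S\times[-3,3])\cup B_j,\qquad i,j\in\{0,1\},
\]
where $S$ is closed and the collar $S\times[-3,3]$ has the same M\"obius structure in all four. Its \emph{alternating sum} is $Z_{00}-Z_{01}-Z_{10}+Z_{11}$.

\begin{lemma}\label{lem:paste}
If all $Z_{ij}$ are Kleinian, then the alternating sum of the classes $\langle Z_{ij}\rangle$ is zero.
\end{lemma}

\begin{proof}
Choose a fine atlas on the polyhedron $A_0\cup A_1\cup(S\times[-3,0])$. It gives a family $\A_i$ on $Z_{ij}$, independent of $j$, that covers $A_i\cup(S\times[-3,0])$. The two families agree over $S\times[-2,3]$. Choose matching conformal metrics. Form the amalgam of $\A_0$ with base $Z_{0j}\times[0,T]$, and cut it along all walls.

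For large $T$, the part of the inner cell over $A_0\cup(S\times[-3,-1])$ lies in the base. It meets the rest of the cut space only over $S\times\{-1\}$. Replace it by the corresponding part of the inner cell of $\A_i$, and call the result $X_{ij}$. The boundary of its thickening consists of $Z_{ij}\times\{0\}$, a front depending only on $j$, and a back depending only on $i$. It therefore suffices to show that this thickening is a block.

Let $W_0$ be a compact convex manifold having $Z_{ij}\times\{0\}$ as part of its boundary, and put $W=\Nb_T(W_0)$. Enlarge $X_{ij}$ by the part of $W$ outside the end of $Z_{ij}$. Split a path of length at most $\kappa$ where it enters or leaves the replaced or added part, and apply Lemma~\ref{lem:lift}. The path lifts either to a cell of $\A_0$ other than the inner one, or to the inner cell of $\A_i$ enlarged in this way. The first case was treated in Proposition~\ref{prop:outer}.

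In the second case, work in the universal cover $\HH^n$ of the complete manifold containing $W_0$. Let $x$ lie in the inner cell and in a slab $D$. The shortest segment from $x$ to $\wt W_0$ stays on the negative side of every wall. As $D$ is fat, the segment leaves $D$ only at bounded distance from $\wt W_0$. So it lies in $D\cup\wt W$ if $T$ is large. Any two points of the inner cell are thus joined in that cell within the union of $\wt W$ and two slabs, and Lemma~\ref{lem:union} applies.

Hence the holonomy covers of the components of the enlarged space are straight. The lift of a short loop either closes up in the complete manifold containing $W_0$, or stays in one half-space. Indeed, if its ends differ by a non-trivial element of $\Gamma'_a$, exactness puts one of them far from the base. Its holonomy thus lies in $\pi_1W_0$ or in some $\Gamma'_a$. As before, the holonomy groups are torsion-free, and we have a block.
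\end{proof}

\begin{prop}\label{prop:fold}
Let $Z$ be a closed M\"obius manifold such that a section of its end vanishes in $\Theta$. In the free abelian group on closed connected M\"obius manifolds, $Z$ is an integral combination of $S^d$ and of alternating sums of quadruples.
\end{prop}

\begin{proof}
Let $V$ be a null-bordism, and let $\mathcal S$ be its flat $S^d$-bundle, which is the unit sphere bundle of $\mathcal T$. Extend the normal field of the boundary to a section of $\mathcal T$ with non-degenerate zeros, and remove a ball around each zero. Up to homotopy, each new boundary component carries the data of the M\"obius sphere $S^d$ with one of its two co-orientations.

We obtain a section $f$ of $\mathcal S\times\R\to V$, whose last coordinate we call the height. Near $\partial V$ it is a product of the M\"obius structure with an interval. The manifold $Z$ and some spheres lie at height $0$, the other spheres at height $1$, and the interior in between. We also have a stable isomorphism from $TV$ to the vertical tangent bundle along $f$, which near $\partial V$ is the differential of $f$ in flat charts.

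On each component of $V$, the only obstruction to destabilising this isomorphism lies in $\pi_n(O/O(n))$. This group is $\Z/2$ for odd $n$ and $\Z$ for even $n$. Folding the tangent bundle along a small sphere changes the obstruction by a generator. For even $n$ the obstruction is detected by the Euler number, and folding along the boundary of a domain in a ball changes it by the Euler characteristic of the domain times a generator. So we can remove it by folding along the boundary of a non-empty domain $V_-$, contained in one interior ball in each component.

The relative Gromov--Phillips theorem for open manifolds \cite{Gr} makes $f$ a local diffeomorphism, in flat charts, outside the balls. Inside them we use Eliashberg's folding theorem \cite[Theorem~2.2]{El}. It states that an equidimensional formal folded map, which is genuine near a closed set and whose fold meets every component of the complement, is homotopic relative to that set to a genuine map with the same fold. We apply it with target $S^d\times(0,1)$.

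Now $V=V_+\cup V_-$, and $f$ immerses both parts, on the same side of their common boundary. Extend both across the fold by the same collar. For almost all $t$, the slices $A_t\subset V_+$ and $A_t'\subset V_-$ at height $t$ are compact M\"obius manifolds with identified collars of their boundaries.

For any such pair $(A,A')$, Lemma~\ref{lem:complete} gives a closed M\"obius manifold $A'\cup C$. Modulo alternating sums of quadruples, the difference
\[
\delta(A,A')=(A\cup C)-(A'\cup C)
\]
does not depend on $C$. In particular, it is unchanged when the same piece is attached to both $A$ and $A'$.

Vertical flow identifies nearby slices of the extended manifolds. So every height has a neighbourhood in which all pairs $(A_t,A'_t)$ are obtained from a single pair by deleting a common piece of the collar. Hence $\delta(A_t,A'_t)$ is constant. Compare $t=0$ with $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
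The condition is necessary, as one sees by truncating the cusps. Conversely, let $Z$ be the union of the flat sections, viewed as M\"obius manifolds, and write $Z$ as in Proposition~\ref{prop:fold}. In this identity the components cancel in pairs.

Form a polyhedron from $Z$, the spheres, and the spaces $A_0\cup A_1\cup(S\times[-3,3])\cup B_0\cup B_1$ of the quadruples, joining each cancelling pair by a cylinder. Choose a fine atlas on it, and an $r$-exact system with $r$ large. Each occurrence of a manifold $Z'$ receives a family $\A$, and hence a class $\langle B(Z',\A)\rangle$. We make three observations about these classes.

First, they agree on cancelling pairs. Indeed, the families $\A'$ and $\A''$ of two close slices of a cylinder together form a family. Apply \eqref{eq:front} to $\A'\cup\A''$, with $\A'$ active and then with $\A''$ active.

Second, the manifolds $B(Z_{ij},\A)$ of a quadruple again form a quadruple. The part of $B$ over a slab depends only on that wall and its neighbours, and meets only the parts over its neighbours. So the parts over the middle of the collar are common to all four manifolds, and contain a closed hypersurface separating the two sides. By Lemma~\ref{lem:paste}, the alternating sum of the four classes is zero.

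Third, the class of a sphere is zero. In this case the base can be filled in to a ball, and the amalgam is straight by Lemmas~\ref{lem:union} and~\ref{lem:lift}. Its holonomy is torsion-free as in Proposition~\ref{prop:outer}, so its front bounds a block.

It follows that $\langle B(Z,\A)\rangle=0$. For the flat metric, $Z\times\{0\}$ is horospherical, and we attach the given cusps to the thickening of $Y(Z,\A)$ along it. The remaining boundary is the front, which vanishes in $\mathcal H$ by \eqref{eq:front}. Lemma~\ref{lem:cap} gives a manifold without boundary that is compact outside the given cusps.
\end{proof}

\section{Computing the obstruction}\label{sec:obstruction}

Let $N$ be a closed flat $d$-manifold with $d\geq2$. By Bieberbach's theorems we may assume that $\pi_1N<\Q^d\rtimes F$. Choose an $F$-invariant positive definite rational form $f$, and let $q$ be the sum of $f$ and a hyperbolic plane. Then $G$ contains $\Q^d\rtimes O(f,\Q)$ and the positive rational dilations, and $N$ is the section of a rational cusp.

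\begin{thm}\label{thm:vanishing}
If a Sylow $2$-subgroup of $F$ permutes the lines of an $f$-orthogonal basis of $\Q^d$, then $[N]=0$ in $\Theta$.
\end{thm}

\subsection{Reduction to a finite $2$-group}
For a finite subgroup $P<O(f,\Q)$, let $E(P)$ be the Thom spectrum of minus its representation on $\R^d$. Let $\mathbf P=\R P^\infty_{-1}$ be the Thom spectrum of minus the sign representation of $C_2$. The subgroup $P\times C_2<G$ fixes a point of $\HH^n$, so the bottom cell of $\mathbf P$ gives a homomorphism
\[
\iota\colon\pi_0E(P)\to\pi_{-1}(E(P)\wedge\mathbf P)\to\Theta.
\]
It is compatible with inclusions, and with conjugation in $O(f,\Q)$. The bottom cell has order $2$, so $2\iota=0$.

The linear holonomy of $N$ defines $x\in\pi_0E(F)$. We claim that
\begin{equation}\label{eq:linear}
[N]=\iota(x).
\end{equation}
The Thom spectrum of $\Q^d\rtimes F$ splits as the wedge of $E(F)$ and a rational spectrum. The group $\pi_0$ of the latter is $(\Lambda^d\Q^d\otimes\det)_F=\Q$. Conjugation by the dilation by $2$ multiplies this summand by $2^d$, but acts trivially on $\Theta$. So the summand maps to zero, which proves \eqref{eq:linear}.

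From now on spectra are localised at $2$, and homology has coefficients in $\F_2$. The next lemma is the form of the Hamrick--Royster theorem that we need. We include a proof by their method of translational involutions.

\begin{lemma}\label{lem:HR}
Let a finite $2$-group $P$ act freely and affinely on a torus $T$ of positive dimension, with faithful linear part. Then $T$ bounds a compact free $P$-manifold.
\end{lemma}

\begin{proof}
Consider subgroups $A<Q<P$ and an injective homomorphism $\tau\colon A\to T[2]$, such that the linear action of $Q$ fixes $\tau(A)$ pointwise and $Q$ preserves the non-empty set
\[
Z=\{z\in T: gz=z+\tau(g)\text{ for all }g\in A\}.
\]
By freeness, $Q$ centralises $A$. We show by descending induction on $|A|$ that $Z$ bounds a free $Q$-manifold. The case $A=1$, $Q=P$ is the lemma.

First we find a $Q$-fixed element $u\in T[2]\setminus\tau(A)$. Each character $\chi\colon A\to\{\pm1\}$ occurring in the linear part gives a $Q$-invariant subtorus, which contains a $Q$-fixed element $u_\chi$ of order $2$. Suppose that $u_\chi=\tau(g_\chi)$ for all $\chi$. Draw an arrow $\chi\to\chi'$ when $\chi'(g_\chi)=-1$. By faithfulness an arrow leaves every vertex, so there is a shortest directed cycle $J$. It has no chords, so $g=\prod_{\chi\in J}g_\chi$ satisfies $\chi(g)=-1$ for all $\chi\in J$. Thus $g\neq1$, and $\tau(g)=2v$ for some $v$ that is negated by the linear part of $g$. Then $g$ fixes $z+v$ for $z\in Z$, a contradiction.

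Now let $C_2$ act on $Z\times[-1,1]$ by $(z,t)\mapsto(z+u,-t)$. The action of $Q\times C_2$ is free away from the disjoint sets $Z_g\times\{0\}$, where $Z_g=\{z\in Z:gz=z+u\}$. Remove their tubular neighbourhoods. The new boundary consists of products of $Z_g$ with the sphere of a representation of the centraliser $C_Q(g)$, on which $(g,-1)$ acts antipodally. Each non-empty $Z_g$ bounds a free $C_Q(g)$-manifold, by induction applied to $A\times\langle g\rangle$. So we can fill in the new boundary freely. The quotient by $C_2$ is a free $Q$-manifold with boundary $Z$.
\end{proof}

Let $P$ be a Sylow $2$-subgroup of $F$. The transfer followed by the inclusion, $E(F)\to E(P)\to E(F)$, is the identity on homology, and hence an equivalence. So $x$ is the image of some $y\in\pi_0E(P)$ whose homology class is the transfer of that of $x$. This transfer is the class of the cover $T/P$ of $N=T/F$, and it vanishes by Lemma~\ref{lem:HR}.

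Under the hypothesis of Theorem~\ref{thm:vanishing}, $f$ is a sum of multiples of standard forms of ranks $d_j$, with $P<\prod O(d_j,\Z)$. We enlarge $P$ to a Sylow $2$-subgroup of this product. Comparing orders, it is also a Sylow $2$-subgroup of
\[
\overline O=\prod O(d_j,\F_3).
\]
It remains to show that $\iota(y)=0$ for every $y\in\pi_0E(P)$ with zero homology class.

\subsection{Using the fusion of $\overline O$}

\begin{lemma}\label{lem:fusion}
If two homomorphisms from a finite $2$-group to $O(m,\Z)$ are conjugate in $O(m,\F_3)$, then they are conjugate in $O(m,\Q)$.
\end{lemma}

\begin{proof}
The conjugating elements form a smooth scheme over $\Z[1/2]$, so there is one over $\Z_3$. The two representations thus have the same character, and we regard them as two invariant forms on one rational module. Each isotypic component gives two totally positive hermitian forms over a division algebra $D$. By \cite{Ro}, $D$ is a subfield of a $2$-power cyclotomic field, or a definite quaternion algebra over a real such field. The maximal real subfield $K$ of its centre has a single dyadic place.

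If $D=K$, the ratio of the discriminants defines a totally real extension $K'/K$ of degree at most $2$, unramified outside $2$ and split above $3$. Its Galois closure is a $2$-extension of $\Q$ with no quadratic subfield other than $\Q(\sqrt2)$. It is therefore cyclic with $3$ inert, and so $K'=K$. In the other cases the isometry group is connected.

By Lang's theorem and Hensel's lemma, the two forms are now isometric at every odd place. They are isometric at the real places, hence at the dyadic place by reciprocity, and hence globally by the Hasse principle \cite[Chapters~6 and~10]{Sch}.
\end{proof}

For each double coset $PgP\subset\overline O$, consider the transfer $E(P)\to E(P\cap g^{-1}Pg)$. We follow it by the inclusion into $E(P)$, or by conjugation by $g$, realised in $O(f,\Q)$ through Lemma~\ref{lem:fusion}. Summing over the double cosets gives two self-maps $\nu$ and $\omega$ of $E(P)$, respectively, with $\iota\nu=\iota\omega$.

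On homology, $\nu$ is multiplication by the odd number $[\overline O:P]$, so $\nu$ is an equivalence. By the double coset formula, $\omega$ induces the composite $H_*(P)\to H_*(\overline O)\to H_*(P)$, which is an idempotent with image $H_*(\overline O)$. Let $E'$ be the mapping telescope of $\omega\nu^{-1}$. Since $\iota\omega\nu^{-1}=\iota$, it is enough to show that $y$ dies in $\pi_{-1}(E'\wedge\mathbf P)$.

Fiedorowicz and Priddy \cite[Chapter~IV]{FP} computed the sum of the homologies of the orthogonal groups of all non-degenerate quadratic spaces over $\F_3$. Under orthogonal sum, it is the commutative algebra generated by the homology classes $v_i$ and $y_i$ ($i\geq0$) of the two groups of rank one, subject only to $v_i^2=y_i^2$. So it is polynomial on the $v_i$ and exterior on the $v_i+y_i$.

In particular $H_*(\overline O)$ is spanned by the images of diagonal subgroups. Each of these is conjugate into $P$, where it acts on $\R^d$ by the sum of its coordinate signs. Put $V=H_*(\mathbf P)$. As a comodule over the dual Steenrod algebra, $H_*(E'\wedge\mathbf P)$ is therefore a direct summand of
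\begin{equation}\label{eq:comodule}
V\otimes\bigotimes_j\ \bigoplus_{a+b=d_j}\mathrm{Sym}^aV\otimes\Lambda^bV.
\end{equation}

\subsection{A vanishing range}
For a comodule $L$, write $H^p(L)=\mathrm{Ext}^p(\F_2,L)$, graded by internal degree.

\begin{prop}\label{prop:ext}
Let $L$ be a tensor product of $V$ with symmetric and exterior powers of $V$. Then $H^p(L)$ vanishes in degrees less than $p$, for all $p\geq1$.
\end{prop}

\begin{proof}
The lowest degree in a minimal injective resolution increases at each step. So it suffices to show that $H^1(L)$ vanishes in degrees $\leq0$.

Comodules are representations of the group scheme of additive series $\xi(t)=t+\xi_1t^2+\xi_2t^4+\cdots$, and $V$ is dual to $t^{-1}\F_2[t]$. It has a basis $c_j$, $j\geq-1$, with $c_j$ of degree $j$, and the series $c(t)=\sum c_jt^j$ is invariant. So are the element $z=c_{-1}$ and the residue in $t$, because $\xi'=1$.

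Put $R=\mathrm{Sym}\,V$ and $\overline R=R/(z)$, and let $R_a$, $\overline R_a$ be their parts of polynomial degree $a$. Substituting $\xi$ changes $c_{2^i-2}$ by $z\xi_i$ plus terms involving only earlier $\xi_j$. So once $z$ is inverted, there is a unique substitution killing all these coefficients. Thus $R[z^{-1}]$ is cofree, and so is its tensor product with any comodule.

Call a comodule $L$ \emph{residual} if there is an equivariant homogeneous map $\ell\mapsto g_\ell(t)$, from $L_{<0}$ to Laurent series over $L$, with $\Res g_\ell=\ell$. A comodule in non-negative degrees is residual. We claim that if $L$ is residual, then so is $R_a\otimes L$, and $H^1(R_a\otimes L)$ vanishes in degrees $\leq0$.

Since $\xi$ is additive, sending $c_j$ to the coefficient of $w^j$ in $c(t+w)$ defines an equivariant ring map $\theta\colon\overline R\to R((t))$. Modulo $z$, the series $\theta(m)$ is a power series with constant term $m$. Consider the map
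\[
(\overline R_a\otimes L)_{<0}\to(R_a\otimes L)_{<0},\qquad m\otimes\ell\mapsto\Res\bigl(\theta(m)g_\ell\bigr).
\]
Modulo $z$, it is the identity plus terms raising the degree in $\overline R$. So it splits off the multiples of $z$ as a direct summand of $(R_a\otimes L)_{<0}$. Its image consists of residues by construction, and $zm=\Res(c(t)m)$. Hence $R_a\otimes L$ is residual. The splittings also show that multiplication by $z$ is injective on $H^1(R_a\otimes L)$ in degrees $\leq0$, for all $a$. The colimit is cofree, and the claim follows.

Now $\Lambda^1V=R_1$, and $\Lambda^bV$ lies in non-negative degrees for $b\neq1,2$. So the proposition holds when no factor is $\Lambda^2V$. We finish by induction on the number of such factors.

Suppose that it holds for $L$. Because of the factor $V$, the comodule $L$ is acyclic for $Sq^1$. So is the cokernel of its injective hull, and this cokernel lies in degrees $\geq1$. By acyclicity, the cokernel agrees with its own injective hull in degrees $\leq2$. Thus $H^2(L)$ vanishes in degrees $\leq2$. Consider the exact sequence
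\[
0\to V^{(2)}\to\mathrm{Sym}^2V\to\Lambda^2V\to0,
\]
where the comodule of squares $V^{(2)}$ lies in degrees $\geq-2$. Both $H^1(\mathrm{Sym}^2V\otimes L)$ and $H^2(V^{(2)}\otimes L)$ vanish in degrees $\leq0$, and hence so does $H^1(\Lambda^2V\otimes L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
The spectrum $E'\wedge\mathbf P$ is bounded below and has finite homotopy groups. By \eqref{eq:comodule} and Proposition~\ref{prop:ext}, its Adams spectral sequence has nothing of positive filtration in stem $-1$. So $\pi_{-1}(E'\wedge\mathbf P)$ injects into homology, and $y$ dies there. Therefore $[N]=\iota(y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d=1$ take a once-punctured torus. For $d\geq2$, by Theorems~\ref{thm:criterion} and~\ref{thm:vanishing} we only need to find a suitable form $f$, and then keep the component containing the cusp.

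In case (iii), take the standard form. This includes $2$-groups, because every finite $2$-subgroup of $\mathrm{GL}(d,\Q)$ is conjugate to a group of signed permutations \cite[\S1]{Se}.

If $F$ is abelian, each irreducible rational summand has the form $\Q(\zeta_{2^k})\otimes\Q(\zeta_m)$ with $m$ odd. The Sylow $2$-subgroup acts on the first factor only. Take the product of a standard form on the first factor with a diagonalised invariant form on the second.

In case (i), take any $f$, and split $\Q^d$ orthogonally into irreducible representations of a Sylow $2$-subgroup. By \cite{Ro}, each has endomorphism algebra $\Q$, $\Q(i)$ or a definite quaternion algebra over $\Q$. Its invariant form is thus unique up to scale. By the case of $2$-groups, it is a multiple of the standard form in a basis that is permuted up to sign.
\end{proof}

\subsection{The remaining cases}\label{sec:remaining}
In case (i) the proof realises every rational flat metric on $N$, up to scale, and these metrics are dense among all flat metrics on $N$. A holonomy element always has the eigenvalue $1$, so case (i) applies whenever $d\leq4$.

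For an arbitrary flat manifold, \eqref{eq:linear} shows that the obstruction $[N]$ has order at most $2$. We have not proved that it vanishes when no $F$-invariant form satisfies the hypothesis of Theorem~\ref{thm:vanishing}. Its vanishing for one choice of $f$ would settle the question of Farrell and Zdravkovska for that manifold. Nor do we decide when the hyperbolic manifold can be chosen orientable; by \cite{LR}, this is not always possible.

\end{document}
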